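\documentclass[10pt, a4paper]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Ann{\operatorname{Ann}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Tor{\operatorname{Tor}}
\def\supp{\operatorname{supp}}
\def\depth{\operatorname{depth}}
\def\Spec{\operatorname{Spec}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\un}{\underline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}

\begin{document}
\title{On the Squarefree Structure of $F$-Pure Rings}
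\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every complete $F$-pure local ring is, over a suitable Noether normalization, a squarefree multigraded module defined over a finite field. The same holds for Frobenius split affine and graded algebras, and there is a version in characteristic zero. This extends the description of $F$-pure rings with finite local cohomology to non-Cohen-Macaulay loci of any dimension. As applications, Hochster's formula holds for every $F$-pure local ring, and every complete one with perfect residue field has finite $F$-representation type over a parameter subring. An example shows that $F$-purity cannot be omitted.\\
{\it Keywords:} $F$-pure ring, squarefree module, Noether normalization, dd-sequence, Stanley-Reisner ring.\\
{\it AMS Classification:} 13A35, 13H10, 13F55, 13D45.
\end{abstract}

\section{Introduction}
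Squarefree modules were introduced by Yanagawa \cite{y1}. A finitely generated $\N^d$-graded module $N$ over $k[x_1,\ldots,x_d]$ is called squarefree if the multiplication $x_i:N_a\to N_{a+e_i}$ is bijective whenever $a_i>0$. We use the same word for the completion of such a module. A squarefree module is determined by $2^d$ finite dimensional vector spaces and the maps between them, and much of the theory of Stanley-Reisner rings carries over to it \cite{y1,y2}.

Now let $R$ be a complete local ring with coefficient field $k$, let $\un x=(x_1,\ldots,x_d)$ be a system of parameters and $A=k[[x_1,\ldots,x_d]]$. Several structure theorems say that $R$ is a squarefree $A$-module of a special shape. If $R$ is Cohen-Macaulay, it is free. If $R$ is sequentially Cohen-Macaulay and $\un x$ is good in the sense of N.~T.~Cuong and D.~T.~Cuong \cite{cc2}, it is a direct sum of modules $A/(x_{j+1},\ldots,x_d)$. If $R$ is Buchsbaum, it is a direct sum of syzygies of $k$ by a theorem of Goto \cite{g}. The last result applies to $F$-pure rings whose lower local cohomology modules have finite length, since these are Buchsbaum by Schenzel \cite{s} in the graded case and by Goto-Ogawa \cite{go} in general; see \cite{m,bms} for $F$-injective and Du Bois rings. For $F$-pure rings with a non-Cohen-Macaulay locus of positive dimension we know of no comparable description. On the other hand, since the work of Hochster-Roberts \cite{hr} and Reisner \cite{r}, $F$-pure rings have been found to share many properties with Stanley-Reisner rings (see for instance \cite{dgn}). This suggests a question: is every $F$-pure ring a squarefree module over one of its Noether normalizations?

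We show that the answer is yes, with no restriction on the dimension, the singularities or the residue field. {\it Every complete $F$-pure local ring has a system of parameters over which it is a squarefree module, and this module is defined over a finite field.} The ring need not carry any grading itself. The parameters can be taken to be a dd-sequence, and any finite set of ideals compatible with a Frobenius splitting can be made homogeneous.

In Section 2 we construct a multigrading one variable at a time, and find that the only obstruction is the variation of certain finite dimensional representations along subvarieties. As for the p-standard systems of parameters of \cite{c,k}, the last parameter is chosen first. The main theorems are proved in Section 3, where a Frobenius splitting and Lang's theorem are used to exclude this variation. There we also prove a converse, treat characteristic zero, and construct a local ring which is not multigraded over any Noether normalization. Section 4 contains Hochster's formula for $F$-pure rings and other applications.

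\section{Squarefree modules}
Throughout, $k$ is a field with prime field $k_0$. We treat three cases in parallel.
\begin{itemize}
\item[(L)] $R$ is a complete Noetherian local ring with a fixed coefficient field $k$.
\item[(A)] $R$ is a finitely generated $k$-algebra.
\item[(G)] $R$ is a finitely generated $\N$-graded $k$-algebra with $R_0$ finite over $k$. Here modules are $\Z$-graded, and variables and parameters are homogeneous of positive degree.
\end{itemize}
We write $B\la x_1,\ldots,x_r\ra$ for the power series ring over $B$ in case (L), and for the polynomial ring in the other cases. A {\it Noether normalization} of $R$ is a subring $k\la x_1,\ldots,x_d\ra$ over which $R$ is finite.

The induction requires modules with operators. Let $\Lambda$ be a finite dimensional $k_0$-algebra, and put $B\Lambda=B\otimes_{k_0}\Lambda$ for a commutative $k_0$-algebra $B$. Modules are finitely generated, except for Frobenius pushforwards and where the contrary is evident.

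\begin{definition}
Let $J$ be a finite set. A {\it $J$-cube} $V$ of $B\Lambda$-modules is a family of modules $V_\sigma$, $\sigma\subseteq J$, with compatible maps $V_\sigma\to V_\tau$ for $\sigma\subseteq\tau$. Equivalently, $V$ is a $B\Lambda_J$-module, where $\Lambda_J$ is the tensor product of $\Lambda$ with the incidence algebra of the poset of subsets of $J$. Put
$$\Phi(V)=\bigoplus_{a\in\N^J}V_{\supp a}\,x^a,$$
with the sum replaced by the product in case (L). Let $x_i$ act through the maps $V_{\supp a}\to V_{\supp a\cup\{i\}}$. Then $\Phi(V)$ is a finitely generated module over $B\la x_J\ra\Lambda$, where $x_J=(x_i)_{i\in J}$.

A module over $k\la x_1,\ldots,x_d\ra\Lambda$ is {\it squarefree} if it is isomorphic to $\Phi(V)$ for a $\{1,\ldots,d\}$-cube $V$ of $k\Lambda$-modules. In case (G) the modules $V_\sigma$ are graded, and the maps between them and the isomorphism have degree zero.
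\end{definition}

\begin{remark}\label{rmk}
i) For $\Lambda=k_0$ this is Yanagawa's notion. The Stanley-Reisner ring of a complex $\Delta$ corresponds to the cube with $V_\sigma=k$ for $\sigma\in\Delta$ and $V_\sigma=0$ otherwise.\\
ii) Let $B=B_0\la x_j\ra$ with $j\notin J$. Suppose that $V\simeq\Phi(V')$ for a $\{j\}$-cube $V'$ of $B_0\Lambda_J$-modules. Then $V'$ is a $(J\cup\{j\})$-cube of $B_0\Lambda$-modules, and as such it satisfies $\Phi(V')\simeq\Phi(V)$.\\
iii) For $\sigma\subseteq J$ define the cube $V^\sigma$ by $V^\sigma_\tau=V_{\sigma\cup\tau}$. Let $n_i$, $i\in J$, be positive integers. Sorting the exponents by their residues modulo the $n_i$, we get
$$\Phi(V)\simeq\bigoplus_{0\leq b_i<n_i}\Phi(V^{\supp b})$$
as modules over $B\la x_i^{n_i}: i\in J\ra$, with shifts in case (G).\\
iv) In case (L), let $R$ be sequentially Cohen-Macaulay with dimension filtration $D_0\subset\cdots\subset D_t=R$ and $d_i=\dim D_i$. Let $\un x$ be a good system of parameters, that is, $D_i\cap(x_{d_i+1},\ldots,x_d)R=0$ for all $i<t$. Then $x_{d_i+1},\ldots,x_d$ kill $D_i$, and $D_i/D_{i-1}$ is free over $k[[x_1,\ldots,x_{d_i}]]$. So the filtration splits, and $R$ is a direct sum of modules $A/(x_{d_i+1},\ldots,x_d)$.
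\end{remark}

The first lemma produces a grading in one variable.

\begin{lemma}\label{one}
Let $B=B_0\la x\ra$ with $B_0$ Noetherian, let $C$ be a $B\Lambda$-module and $G$ a $B_0\Lambda$-module, and put $G\la x\ra=B\otimes_{B_0}G$. Suppose that there are $B\Lambda$-linear maps $u:C\to G\la x\ra$ and $v:G\la x\ra\to C$ such that both $uv$ and $vu$ are multiplication by $x$. Put $C_0=u^{-1}(G)$. Then $C_0$ is finitely generated over $B_0$ and
$$C\simeq\Phi(C_0\stackrel{u}{\longrightarrow}G).$$
\end{lemma}
\begin{proof}
The map $v$ is injective since $uv$ is. For $c\in C$ write $u(c)=g+xf$ with $g\in G$ and $f\in G\la x\ra$. Then $c-v(f)\in C_0$. If $v(f)\in C_0$, then $xf\in G$, so $f=0$. Hence $C=C_0\oplus v(G\la x\ra)$ as $B_0\Lambda$-modules. The module $C_0\simeq C/v(G\la x\ra)$ is finitely generated over $B_0$, because the quotient is killed by $x=vu$. Since $xc=v(u(c))$ for $c\in C_0$, the map
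$$c+\sum_{n\geq1}g_nx^n\longmapsto c+v\Big(\sum_{n\geq 1}g_nx^{n-1}\Big)$$
is the required isomorphism.
\end{proof}

\begin{definition}
Let $B=k\la t_1,\ldots,t_j\ra$ have fraction field $K$. A $B\Lambda$-module $C$ is {\it generically constant} if $K\otimes_BC$ is a direct summand of $K\otimes_kE$ for some $k\Lambda$-module $E$. Gradings are ignored in this definition.
\end{definition}

\begin{lemma}\label{step}
Let $j\geq1$ and let $C$ be a generically constant module over $B\Lambda$, where $B=k\la t_1,\ldots,t_j\ra$. Then $B$ has a Noether normalization $B_0\la x\ra$, with $B_0=k\la t'_1,\ldots,t'_{j-1}\ra$, over which
$$C\simeq\Phi(C_0\to B_0\otimes_kE)$$
for a $B_0\Lambda$-module $C_0$ and a $k\Lambda$-module $E$.
\end{lemma}
\begin{proof}
Let $E'$ be an indecomposable $k\Lambda$-module, and let $D$ be the division algebra $\End(E')/\operatorname{rad}$. The ring $B\otimes_kD$ is a polynomial or power series ring over $D$, hence a domain. So $K\otimes_kD$ is a domain of finite dimension over $K$, that is, a division ring. Therefore $\End(K\otimes_kE')=K\otimes_k\End(E')$ is local. By the Krull-Schmidt theorem, $K\otimes_BC\simeq K\otimes_kE_1$ for some $k\Lambda$-module $E_1$. Clearing denominators and killing torsion, we obtain $0\neq x\in B$ and maps
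$$u:C\to B\otimes_kE_1,\qquad v:B\otimes_kE_1\to C,\qquad uv=x,\quad vu=x.$$

In case (G) these data can be chosen homogeneous. Indeed, let $K'$ be obtained from $B$ by inverting the nonzero homogeneous elements. A nonzero homogeneous component of the equation $vu=x$ shows that $K'\otimes_BC$ is a graded direct summand of a finite sum of shifts of modules $K'\otimes_kE'$, with $E'$ indecomposable. The ring of degree zero endomorphisms of $K'\otimes_kE'$ is finite over the field $K'_0$ and is contained in $\End(K\otimes_kE')$, so it is local. Thus $K'\otimes_BC\simeq K'\otimes_kE_1$ for a graded $E_1$. We clear homogeneous denominators, and shift $E_1$ so that $u$ has degree zero.

After multiplying $v$ and $x$ by $t_1$, we may assume that $x$ is not a unit. Then $x$ is the last variable of a Noether normalization $B'=B_0\la x\ra$ over which $B$ is free. In cases (L) and (G), complete $x$ to a system of parameters. In case (A), change the variables so that $x$ is, up to a scalar, monic in $t_j$. Consequently $B\otimes_kE_1\simeq B'\otimes_kE$ over $B'$, where $E$ is a sum of copies of $E_1$, shifted in case (G). Now apply Lemma \ref{one} with $G=B_0\otimes_kE$.
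\end{proof}

Repeating this step leads to a criterion which is valid in every characteristic.

\begin{proposition}\label{criterion}
Let $S=k\la t_1,\ldots,t_d\ra$ and let $M$ be an $S\Lambda$-module with the following property.
\begin{itemize}
\item[$(*)$] If $B\la x_{j+1},\ldots,x_d\ra$ is a Noether normalization of $S$, where $B=k\la t'_1,\ldots,t'_j\ra$ and $j\geq 1$, and if $M\simeq\Phi(V)$ over it for a $\{j+1,\ldots,d\}$-cube $V$ of $B\Lambda$-modules, then $V$ is generically constant.
\end{itemize}
Then $M$ is squarefree over some Noether normalization $k\la x_1,\ldots,x_d\ra$ of $S$.

Moreover, let $M^{(j)}$ be the part of $M$ of degree one in $x_j$, a module over $k\la x_i:i\neq j\ra$. One can arrange that for every $j$
\begin{equation}\label{flag}
M^{(j)}\simeq\Phi\big(k\la x_1,\ldots,x_{j-1}\ra\otimes_kE_j\big)
\end{equation}
for some $\{j+1,\ldots,d\}$-cube $E_j$ of $k\Lambda$-modules.
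\end{proposition}
\begin{proof}
We construct presentations $M\simeq\Phi(V)$ as in $(*)$ by decreasing induction on $j$. For $j=d$ take $B=S$ and $V=M$. Given one for $j\geq1$, put $J=\{j+1,\ldots,d\}$ and apply Lemma \ref{step} to the $B\Lambda_J$-module $V$. Call the new variable $x_j$. By Remark \ref{rmk}, (ii), we get a presentation for $j-1$ over $B_0\la x_j,\ldots,x_d\ra$. The case $j=0$ is the first assertion.

At the step which introduces $x_j$, the part of degree one in $x_j$ is $\Phi(B_0\otimes_kE)$. The later steps do not change this part, and they replace $B_0$ by the subring $k\la x_1,\ldots,x_{j-1}\ra$, over which $B_0$ is free. This gives (\ref{flag}).
\end{proof}

\section{$F$-pure rings}
Until Theorem \ref{zero} the characteristic is $p>0$, and $q$ denotes $p^e$. We write $F^e_*M$ for the module obtained from $M$ by restricting scalars along the $e$-th power of the Frobenius map. The action of $\Lambda$ is unchanged. A ring $R$ is {\it $F$-split} if the Frobenius map $R\to F_*R$ has an $R$-linear retraction $\varphi$, and an ideal $I$ is {\it $\varphi$-compatible} if $\varphi(F_*I)\subseteq I$. For complete local rings and for $F$-finite rings, being $F$-split is equivalent to being $F$-pure \cite{f,hr}.

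\begin{definition}
(i) An $S\Lambda$-module $M$ is {\it $F$-recurrent} if it is a direct summand of $(F^e_*M)^{\oplus n}$ for some $e,n\geq1$. Gradings are ignored. This property passes from $S$ to every Noether normalization of $S$.\\
(ii) Let $K$ be a field. A finite dimensional $K\Lambda$-module is {\it arithmetic} if it is a direct summand of $K\otimes_{\FF_p}E$ for a finite $\Lambda$-module $E$. It is enough that it be a direct summand of an arbitrary direct sum of copies of $K\otimes_{\FF_p}E$.
\end{definition}

We shall use Lang's theorem \cite{l} in the following form. If a finite dimensional vector space over an algebraically closed field has an additive bijection $\alpha$ with $\alpha(cw)=c^q\alpha(w)$, then it has a basis of vectors fixed by $\alpha$.

\begin{lemma}\label{lang}
Let $X$ be a finite dimensional $K\Lambda$-module.
\begin{itemize}
\item[i)] If $X$ is a direct summand of $F^e_*X$ for some $e\geq1$, then $X$ is arithmetic.
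\item[ii)] If $X$ is arithmetic, it is defined over a finite subfield of $K$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $\alpha:X\to F^e_*X$ be a split injection, and let
$$X_\infty=\varinjlim\big(X\stackrel{\alpha}{\longrightarrow}F^e_*X\stackrel{\alpha}{\longrightarrow}F^{2e}_*X\longrightarrow\cdots\big).$$
The powers of a retraction of $\alpha$ define a $K\Lambda$-linear retraction of $X\to X_\infty$. Each $F^{ne}_*X$ is a vector space of dimension $\dim_KX$ over $K^{1/q^n}$. Hence $X_\infty$ is a $K_\infty\Lambda$-module of finite dimension over the perfect closure $K_\infty$ of $K$. The map $\alpha$ induces a $q$-semilinear bijection of $X_\infty$ which commutes with $\Lambda$. By Lang's theorem
$$\overline K\otimes_{K_\infty}X_\infty=\overline K\otimes_{\FF_q}E,$$
where $E$ is the finite $\Lambda$-module of fixed vectors. As a $K\Lambda$-module, $X$ is therefore a direct summand of $\overline K\otimes_{\FF_q}E$, and so of $\overline K\otimes_{\FF_p}E$. The latter is a direct sum of copies of $K\otimes_{\FF_p}E$.

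(ii) Let $K_1$ be the algebraic closure of $\FF_p$ in $K$, and let $Y$ be an indecomposable $K_1\Lambda$-module. By Wedderburn's theorem, $\End(Y)/\operatorname{rad}$ is a finite field extension of $K_1$. It remains a field after tensoring with $K$, so $K\otimes_{K_1}Y$ is indecomposable. By the Krull-Schmidt theorem, each direct summand of $K\otimes_{\FF_p}E$ is defined over $K_1$, hence over a finite subfield.
\end{proof}

The next lemma is the heart of the matter. The difficulty is that the grading of $\Phi(V)$ has no relation to the Frobenius splitting. The proof begins by passing to homogeneous components, a device familiar from \cite{gg}.

\begin{lemma}\label{key}
Let $B=k\la t_1,\ldots,t_j\ra$, $j\geq0$, have fraction field $K$, and let $V$ be a $J$-cube of $B\Lambda$-modules. If $\Phi(V)$ is $F$-recurrent over $B\la x_J\ra$, then the $K\Lambda_J$-module $K\otimes_BV$ is arithmetic.
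\end{lemma}
\begin{proof}
For $i\in J$, regard a $J$-cube as a map $W'\to W''$ of $(J\setminus\{i\})$-cubes. A {\it face operator in direction $i$} is the identity, or one of the functors sending $W'\to W''$ to
$$0\longrightarrow Y\qquad\text{or}\qquad Y\stackrel{\rm id}{\longrightarrow}Y,\qquad\text{where } Y \text{ is } 0,\ W'\text{ or }W''.$$
These are closed under composition, and operators in different directions commute. A {\it face operator} is a product of such functors, one in each direction. Face operators are additive, and they commute with $F^e_*$ and with extension of scalars.

{\it Step 1. The cube $V$ is a direct summand of a finite sum of cubes $F^e_*T(V)$, with $T$ a face operator.}

Put $M=\Phi(V)$ and $P=M^{\oplus n}$. Let $\alpha:M\to F^e_*P$ and $\beta:F^e_*P\to M$ satisfy $\beta\alpha={\rm id}$. Identify $\sigma\subseteq J$ with its vector in $\{0,1\}^J$, so that $V_\sigma=M_\sigma$. For $b\in\Z^J$ with $-q\leq b_i\leq q$ define a cube $V[b]$ by
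$$V[b]_\sigma=F^e_*P_{q\sigma+b},$$
the maps being the multiplications by the $x_i^q$. In direction $i$ this uses the degrees $b_i$ and $b_i+q$. So $V[b]=F^e_*T_b(V)^{\oplus n}$, where $T_b$ acts in direction $i$ by sending $W'\to W''$ to
$$0\to W',\qquad 0\to W'',\qquad W'\to W'',\qquad W''\stackrel{\rm id}{\to}W''$$
for $b_i=-q$, $-q<b_i<0$, $b_i=0$ and $b_i>0$ respectively.

For $m\in M_\sigma$, let $\alpha_b(m)$ be the component of $\alpha(m)$ of degree $q\sigma+b$. For $w\in P_{q\sigma+b}$, let $\beta_b(w)$ be the component of $\beta(w)$ of degree $\sigma$. Since $\alpha(x_im)=x_i^q\alpha(m)$ and $\beta(x_i^qw)=x_i\beta(w)$, we obtain morphisms of cubes $\alpha_b:V\to V[b]$ and $\beta_b:V[b]\to V$.

Let $m\in M_\sigma$. The components of $\alpha(m)$ whose degree $c$ satisfies $c_i>q(\sigma_i+1)$ for some $i$ add up to an element of $\sum_ix_i^{q(\sigma_i+1)}P$. This also holds for the infinite sums in case (L). The map $\beta$ sends that element into $\sum_ix_i^{\sigma_i+1}M$, which is zero in degree $\sigma$. The remaining degrees have the form $q\sigma+b$ with $-q\leq b_i\leq q$. Therefore $\sum_b\beta_b\alpha_b={\rm id}_V$, which proves Step 1.

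{\it Step 2. Let $X\neq0$ be a finite dimensional cube of $K\Lambda$-modules. If $X$ is a direct summand of $F^{e'}_*T(X)$, with $e'\geq1$ and $T$ a face operator, then $X$ is arithmetic.}

Write $T=\prod T_i$, and suppose that $T_i$ is not the identity. If its values have the form $0\to Y$, then $X$ has this form in direction $i$, being a summand of $F^{e'}_*T(X)$. Hence $T_i(X)$ is $X$ or $0$. Otherwise the map of $X$ in direction $i$ is bijective, and again $T_i(X)$ is isomorphic to $X$ or is $0$. Since $T(X)\neq0$, we conclude that $T(X)\simeq X$. Now Lemma \ref{lang}, (i) applies.

{\it Step 3.} Write $K\otimes_BV=X_1\oplus\cdots\oplus X_r$ with the $X_\nu$ indecomposable. Their endomorphism rings are local, and localization commutes with $F^e_*$. So by Step 1 there is a map $f$ from $\{1,\ldots,r\}$ to itself such that $X_\nu$ is a direct summand of $F^e_*T(X_{f(\nu)})$ for some face operator $T$ depending on $\nu$.

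Fix $\nu$. Some iterate $\mu=f^l(\nu)$ is a periodic point of $f$. Going around its cycle, we see that $X_\mu$ satisfies the hypothesis of Step 2. Thus $X_\mu$ is a direct summand of $K\otimes_{\FF_p}E$ for a finite cube $E$. Consequently $X_\nu$ is a direct summand of
$$F^{le}_*T'(K\otimes_{\FF_p}E)=(F^{le}_*K)\otimes_{\FF_p}T'(E)$$
for a face operator $T'$. This is a direct sum of copies of $K\otimes_{\FF_p}T'(E)$, so $X_\nu$ is arithmetic.
\end{proof}

We come to the main results, first for modules and then for rings.

\begin{theorem}\label{modules}
Let $S=k\la t_1,\ldots,t_d\ra$ and let $M$ be an $F$-recurrent $S\Lambda$-module. Then $S$ has a Noether normalization $k\la x_1,\ldots,x_d\ra$ over which $M\simeq\Phi(V)$, where $V$ is a cube of $k\Lambda$-modules defined over a finite subfield of $k$. Moreover, one can arrange that {\rm(\ref{flag})} holds.
\end{theorem}
\begin{proof}
The module $M$ is $F$-recurrent over every Noether normalization of $S$. Lemma \ref{key} therefore gives condition $(*)$, and Proposition \ref{criterion} gives $x_1,\ldots,x_d$ and $V$. By Lemma \ref{key} with $j=0$, the cube $V$ is arithmetic. In case (G) so is each of its graded components. Now apply Lemma \ref{lang}, (ii).
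\end{proof}

\begin{theorem}\label{main}
Let $R$ be a complete $F$-pure local ring, or an $F$-split algebra as in {\rm(A)} or {\rm(G)}. Then $R$ has a Noether normalization $A=k\la x_1,\ldots,x_d\ra$ such that
$$R\simeq\Phi(V)$$
as $A$-modules, where $V$ is a cube of finite dimensional $k$-vector spaces defined over a finite field, and {\rm(\ref{flag})} holds.

If $\varphi$ is a Frobenius splitting and $I_1,\ldots,I_m$ are $\varphi$-compatible ideals, homogeneous in case {\rm(G)}, then $A$ and the isomorphism can be chosen so that each $I_\nu$ corresponds to a subcube of $V$.
\end{theorem}
\begin{proof}
Let $\Lambda$ be the path algebra over $\FF_p$ of the quiver consisting of $m$ arrows with a common target. The inclusions $I_\nu\to R$ make $M=R\oplus I_1\oplus\cdots\oplus I_m$ into an $R\Lambda$-module. The Frobenius map and $\varphi$ both preserve each $I_\nu$, so $M$ is a direct summand of $F_*M$. Apply Theorem \ref{modules} over any Noether normalization $S$ of $R$.
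\end{proof}

Theorem \ref{modules} has a converse. Following Smith-Van den Bergh \cite{sv}, an $A$-module $M$ has {\it finite $F$-representation type} if only finitely many indecomposable $A$-modules, up to isomorphism, occur as direct summands of the modules $F^e_*M$, $e\geq0$.

\begin{theorem}\label{equiv}
Let $R$ be a complete local ring of characteristic $p$ with perfect residue field, and let $M$ be a finitely generated $R$-module. The following conditions are equivalent.
\begin{itemize}
\item[i)] $M$ is $F$-recurrent over some Noether normalization of $R$.
\item[ii)] Over some Noether normalization, $M\simeq\Phi(V)$ with $V$ defined over a finite field.
\item[iii)] $M$ has finite $F$-representation type over some Noether normalization.
\end{itemize}
\end{theorem}
\begin{proof}
$(i\Rightarrow ii)$ is Theorem \ref{modules}.

\noindent$(ii\Rightarrow iii)$. Since $k$ is perfect, $A^q=k[[x_1^q,\ldots,x_d^q]]$. By Remark \ref{rmk}, (iii),
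\begin{equation}\label{frob}
F^e_*M\simeq\bigoplus_{\sigma\subseteq\{1,\ldots,d\}}\Phi(F^e_*V^\sigma)^{\oplus(q-1)^{|\sigma|}}.
\end{equation}
If $V$ is defined over $\FF_{p^r}$, then $F^r_*V^\sigma\simeq V^\sigma$. So only finitely many modules appear on the right.

\noindent$(iii\Rightarrow i)$. Let $\mathcal S_e$ be the set of isomorphism classes of indecomposable summands of $F^e_*M$ over $A$. There are only finitely many possibilities for this set, so $\mathcal S_e=\mathcal S_{e'}$ for some $e<e'$. Then $F^e_*M$ is $F$-recurrent over $A$. This means that $M$ is $F$-recurrent over the Noether normalization $A^q$.
\end{proof}

Now let $k$ have characteristic zero. A finitely generated $k$-algebra $R$ has {\it dense $F$-pure type} if it has a model $R_D$ over a finitely generated subring $D$ of $k$ such that $R_D/\mu R_D$ is $F$-pure for a dense set of maximal ideals $\mu$ of $D$ (see \cite{hw}). This condition is preserved when $D$ is enlarged.

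\begin{theorem}\label{zero}
In case {\rm(A)} or {\rm(G)}, let $k$ have characteristic zero and let $R$ have dense $F$-pure type. Then $R$ is squarefree over some Noether normalization.
\end{theorem}
\begin{proof}
We check $(*)$ for $M=R$. Suppose that $R\simeq\Phi(V)$ over $B[x_J]$, where $B=k[t_1,\ldots,t_j]$. After enlarging $D$, there are a homomorphism $D[t,x_J]\to R_D$ and a cube $V_D$ of $D[t]$-modules, which is a model of $V$, such that $R_D\simeq\Phi(V_D)$. Choose $0\neq g\in D[t]$ such that all terms of $V_D$ are free on $\mathcal U=\Spec D[t,g^{-1}]$. We regard $V_D$ as a family of cubes of vector spaces over $\mathcal U$.

Let $Z\subseteq\mathcal U\times_D\mathcal U$ be the set of points at which the two pull-backs of this family become isomorphic over an extension of the residue field. It is the image of a scheme of finite type, so it is constructible.

Let $\mu$ be such that $R_D/\mu R_D$ is $F$-pure and $g\notin\mu D[t]$, and put $\kappa=D/\mu$. Then $\Phi(V_D/\mu V_D)$ is $F$-recurrent over $\kappa[t,x_J]$. By Lemmas \ref{key} and \ref{lang}, (ii), the cube $\kappa(t)\otimes V_D$ is defined over a finite subfield of $\kappa(t)$, hence over $\kappa$. So $Z$ contains the generic point of the fibre over $\mu$. These points are dense in the irreducible scheme $\mathcal U\times_D\mathcal U$. Therefore $Z$ contains a nonempty open set.

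As $k$ is infinite, there is $b\in k^j$ such that the $k(t)$-valued point $(t,b)$ lies in this open set. Thus $k(t)\otimes_BV$ and $k(t)\otimes_kV(b)$, where $V(b)$ is the fibre at $b$, become isomorphic over an extension of $k(t)$. By the Noether-Deuring theorem they are isomorphic, so $V$ is generically constant.
\end{proof}

One may wonder whether every complete local ring containing a field is squarefree over some Noether normalization. The answer is no, even if one asks only for a multigrading. In the rest of this section $k$ is any field and we are in case (L).

Let $A=k[[x_1,\ldots,x_d]]$. An $A\Lambda$-module is {\it multigraded} if it is the completion of a finitely generated $\Z^d$-graded $k[x_1,\ldots,x_d]\Lambda$-module. Its associated primes are then generated by variables, so its largest submodule of dimension less than a given number is homogeneous. Its modules $\Ext^i_A(-,A)$ are multigraded. So are its local cohomology modules with support in a monomial ideal, when they are finitely generated, and the connecting maps between these preserve degrees.

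The following construction hides a map of modules inside a single module. Let $S=k[[t_1,\ldots,t_n]]$, $r=n+3$, $s=2n+4$ and $S'=S[[z_1,\ldots,z_s]]$. For a map $u:X\to Y$ of $S\Lambda$-modules put
$$\widetilde X=X[[z_1,\ldots,z_s]],\qquad\widetilde Y=Y[[z_1,\ldots,z_r]],\qquad X_+=(z)\widetilde X,\qquad Y_+=(z)\widetilde Y,$$
where $z_{r+1},\ldots,z_s$ act as zero on $\widetilde Y$. Let $\mathcal E(u)$ be the fibre product of the map $X_+\to Y_+$ induced by $u$ and the surjection $(z_1,\ldots,z_r):\widetilde Y^r\to Y_+$. If $U$ is the kernel of this surjection, there is an exact sequence of $S'\Lambda$-modules
$$0\longrightarrow U\longrightarrow\mathcal E(u)\longrightarrow X_+\longrightarrow0.$$

\begin{lemma}\label{hide}
Let $A\to S'$ be a finite local homomorphism of $k$-algebras, and let $P$ be an $S'\Lambda$-module which is free over $S'$. If $N=\mathcal E(u)\oplus P$ is multigraded over $A$, then $X$ and $Y$, regarded as $A\Lambda$-modules through $S'\to S$, have multigradings for which $u$ has degree zero.
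\end{lemma}
\begin{proof}
We have $\dim U\leq n+r<s$, while $N/U$ embeds in $\widetilde X\oplus P$, which has depth at least $s$. So $U$ is the largest submodule of $N$ of dimension less than $s$. Hence $U$ and $N/U$ are multigraded.

Let $\fa$ be the radical of $\Ann_A(X\oplus Y)$, so that $\dim A/\fa\leq n$. The modules $\widetilde X$, $\widetilde Y$ and $P$ have depth at least $n+3$. Therefore $H^i_\fa$ vanishes on them for $i\leq2$. It follows that
$$H^1_\fa(N/U)\simeq X,\qquad H^2_\fa(U)\simeq H^1_\fa(Y_+)\simeq Y,$$
and that the connecting map $H^1_\fa(N/U)\to H^2_\fa(U)$ is $u$.

It remains to see that $\fa$ is a monomial ideal. Let $\fp$ be a minimal prime of $\fa$, of height $c$. After localizing at $\fp$, one of the two local cohomology modules above is nonzero of finite length. By local duality, $\fp$ is a minimal prime of $\Ext_A^{c-1}(N/U,A)$ or of $\Ext_A^{c-2}(U,A)$. So $\fp$ is generated by variables.
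\end{proof}

\begin{example}\label{counter}
Let $H$ be the $\{1,2,3\}$-cube with $H_\sigma=k[[t]]$ for $|\sigma|=1,2$, and $H_\sigma=0$ otherwise. The six maps between the nonzero terms form a hexagon. Let five of them be the identity and let the sixth be multiplication by $1+t$.

A cube is a map between two cubes of one dimension less, so we can apply $\mathcal E$ three times. The dimension of the base ring passes from $1$ to $7$, $25$ and $79$. We obtain a module $M$ over a power series ring $S$ in $79$ variables. Let $R=S\ltimes M$ be its idealization.

Suppose that $R$ is multigraded over a Noether normalization $A$. The map $A\to R\to S$ makes $S$ a finite free $A$-module, so $R\simeq M\oplus S$ over $A$. By Lemma \ref{hide}, used three times, the cube $H$ is multigraded. Going around the hexagon, we find that multiplication by $1+t$ is an endomorphism of $H_{\{1\}}$ of degree zero. The degree zero endomorphisms of a multigraded module form a finite dimensional $k$-algebra. Hence $t$ is algebraic over $k$, which is absurd. Thus $R$ is not multigraded over any Noether normalization.
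\end{example}

\section{Hochster's formula for $F$-pure rings}
Let $(R,\fm)$ be a complete $F$-pure local ring of dimension $d$. We fix $\un x=(x_1,\ldots,x_d)$, $A$ and $V$ as in Theorem \ref{main}. For $\sigma\subseteq\{1,\ldots,d\}$ let $C_\sigma$ be the complex of finite dimensional vector spaces with
$$C_\sigma^i=\bigoplus_{\tau\supseteq\sigma,\ |\tau|=i}V_\tau,$$
whose differential is given by the maps of $V$ with the \v Cech signs. It plays the role of the cochain complex of the link of $\sigma$. Write $\un x(\un n)=(x_1^{n_1},\ldots,x_d^{n_d})$. Part (i) below is Yanagawa's form of Hochster's formula \cite{y2}, which Theorem \ref{main} makes available for $R$.

\begin{proposition}\label{hochster}
With this notation the following statements hold.
\begin{itemize}
\item[i)] For every $i$,
$$H^i_\fm(R)\simeq\bigoplus_{a\in\N^d}H^i(C_{\supp a})\,x^{-a}.$$
In particular, $\depth R$ is the least $i$ such that $H^i(C_\sigma)\neq0$ for some $\sigma$.
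\item[ii)] For every $i$ and all positive integers $n_1,\ldots,n_d$, the Koszul homology satisfies
$$\ell\big(H_i(\un x(\un n);R)\big)=\sum_\sigma\ell\big(H_i(\un x;\Phi(V^\sigma))\big)\prod_{j\in\sigma}(n_j-1).$$
\item[iii)] $\un x$ is a dd-sequence. The ring $R$ is sequentially Cohen-Macaulay if and only if it is a direct sum of $A$-modules of the form $A/(x_{j+1},\ldots,x_d)$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Local cohomology can be computed before completion, by the graded \v Cech complex on $\un x$. In degree $c\in\Z^d$, its term indexed by $\tau$ is $V_{\tau\cup\{j\,:\,c_j>0\}}$ if $\tau$ contains all $j$ with $c_j<0$, and is zero otherwise. If some $c_j>0$, the complex is the cone of an identity map. If $c=-a$ with $a\in\N^d$, it is $C_{\supp a}$.

(ii) follows from Remark \ref{rmk}, (iii).

(iii) By (ii), $L(\un n)=\ell(R/\un x(\un n)R)$ is an integral polynomial of degree at most one in each variable. The coefficient of $n_j$ is the length of $R^{(j)}/(x_i^{n_i}:i\neq j)R^{(j)}$. By (\ref{flag}), this is $n_1\cdots n_{j-1}$ times a function of $n_{j+1},\ldots,n_d$. Therefore $L(\un n)=\sum_{j=0}^da_jn_1\cdots n_j$ with integers $a_j$. This property characterizes dd-sequences among systems of parameters (see \cite{cc1} and \cite[Lemma 3.3]{cc2}). A system of parameters which is a dd-sequence is good \cite[Lemma 3.5]{cc2}, so Remark \ref{rmk}, (iv) gives one implication of the last assertion. The other holds because the dimension filtrations of $R$ over $A$ and over $R$ coincide.
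\end{proof}

Completion preserves $F$-purity and local cohomology, so formula (i) applies to every $F$-pure Noetherian local ring.

\begin{corollary}
Suppose that $k$ is perfect. Then $R$ has finite $F$-representation type over $A$. Let $V$ be defined over $\FF_{p^r}$ and let $q=p^e$ with $r\mid e$. Then
$$F^e_*R\simeq\bigoplus_\sigma\Phi(V^\sigma)^{\oplus(q-1)^{|\sigma|}}$$
as $A$-modules. For every ideal $I$ of finite colength in $A$ and every $i$, the length of $\Tor_i^A(A/I^{[q]},R)$ is a polynomial in such $q$.
\end{corollary}
\begin{proof}
The first two statements follow from (\ref{frob}). The Frobenius map of $A$ is flat and $k$ is perfect, so the length in question is that of $\Tor^A_i(A/I,F^e_*R)$.
\end{proof}

The graded case has a geometric consequence.

\begin{corollary}
Let $X$ be a globally $F$-split projective scheme of dimension $n$ over $k$, and let $L$ be an ample line bundle. There is a finite morphism $\pi:X\to\mathbb P^n_k$, with $\pi^*\mathcal O(1)\simeq L^m$ for some $m>0$, such that every sheaf $\pi_*L^i$, $i\in\Z$, is equivariant for the torus of $\mathbb P^n_k$.
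\end{corollary}
\begin{proof}
The section ring $R=\bigoplus_{i\geq0}H^0(X,L^i)$ is $F$-split. Apply Theorem \ref{main} in case (G). By Remark \ref{rmk}, (iii), we may replace the $n+1$ parameters by powers having a common degree $m$. They define $\pi$. The sheaf $\pi_*L^i$ is associated with $\bigoplus_lR_{i+ml}$. This is $\Phi$ of the part of $V$ in degrees congruent to $i$ modulo $m$, so it is $\Z^{n+1}$-graded.
\end{proof}

\begin{example}
The ring $R=k[[X_1,\ldots,X_5]]/(X_2,X_3)\cap(X_4,X_5)$, considered in the last example of \cite{cc2}, is neither sequentially nor generalized Cohen-Macaulay. Take $x_1=X_1$, $x_2=X_2+X_4$ and $x_3=X_3+X_5$. Then $R/(X_4,X_5)\simeq A$ and $(X_4,X_5)R\simeq(x_2,x_3)A$, so
$$R\simeq A\oplus(x_2,x_3)A.$$
Proposition \ref{hochster}, (ii) recovers the formula $\ell(R/\un x(\un n)R)=2n_1n_2n_3+n_1$ found there.
\end{example}

\begin{example}
Stanley-Reisner rings are $F$-split in positive characteristic and of dense $F$-pure type in characteristic zero. By Theorems \ref{main} and \ref{zero}, the ring $k[\Delta]$ of any $(d-1)$-dimensional complex is squarefree over a homogeneous system of parameters $x_1,\ldots,x_d$. For balanced complexes this is classical: one sums the variables of each colour. For arbitrary complexes, Adams and Reiner \cite{ar} conjectured a formula of Hochster's type for the Betti numbers over one specific system of parameters. Our parameters depend on $\Delta$, so the theorems do not address that conjecture.
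\end{example}

\begin{remark}
The grading in Theorem \ref{main} is a grading of $R$ as an $A$-module, and it need not respect the multiplication of $R$. The proof gives no bound for the degrees of the parameters. We do not know whether the conclusion holds for $F$-injective or Du Bois rings. For log canonical algebras it would follow from Theorem \ref{zero} and the conjecture that they have dense $F$-pure type \cite{hw}.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ar} A. Adams and V. Reiner, A colorful Hochster formula and universal parameters for face rings, arXiv:2007.13021.
\bibitem{bms} B. Bhatt, L. Ma and K. Schwede, The dualizing complex of $F$-injective and Du Bois singularities, Math. Z. 288 (2018), 1143--1155.
\bibitem{c} N. T. Cuong, p-standard systems of parameters and p-standard ideals in local rings, Acta Math. Vietnam. 20 (1995), 145--161.
\bibitem{cc1} N. T. Cuong and D. T. Cuong, dd-sequences and partial Euler-Poincar\'e characteristics of Koszul complex, J. Algebra Appl. 6 (2007), 207--231.
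\bibitem{cc2} N. T. Cuong and D. T. Cuong, On sequentially Cohen-Macaulay modules, Kodai Math. J. 30 (2007), 409--428. Numbers refer to the arXiv version of July 2005.
\bibitem{dgn} A. De Stefani, E. Grifo and L. N\'u\~nez-Betancourt, Local cohomology and Lyubeznik numbers of $F$-pure rings, arXiv:1710.00462.
\bibitem{f} R. Fedder, $F$-purity and rational singularity, Trans. Amer. Math. Soc. 278 (1983), 461--480.
\bibitem{gg} R. Gordon and E. L. Green, Graded Artin algebras, J. Algebra 76 (1982), 111--137.
\bibitem{g} S. Goto, Maximal Buchsbaum modules over regular local rings and a structure theorem for generalized Cohen-Macaulay modules, Adv. Stud. Pure Math. 11 (1987), 39--64.
\bibitem{go} S. Goto and T. Ogawa, A note on rings with finite local cohomology, Tokyo J. Math. 6 (1983), 403--411.
\bibitem{hw} N. Hara and K.-i. Watanabe, $F$-regular and $F$-pure rings vs. log terminal and log canonical singularities, J. Algebraic Geom. 11 (2002), 363--392.
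\bibitem{hr} M. Hochster and J. L. Roberts, The purity of the Frobenius and local cohomology, Adv. Math. 21 (1976), 117--172.
\bibitem{k} T. Kawasaki, On Macaulayfication of Noetherian schemes, Trans. Amer. Math. Soc. 352 (2000), 2517--2552.
\bibitem{l} S. Lang, Algebraic groups over finite fields, Amer. J. Math. 78 (1956), 555--563.
\bibitem{m} L. Ma, $F$-injectivity and Buchsbaum singularities, Math. Ann. 362 (2015), 25--42.
\bibitem{r} G. A. Reisner, Cohen-Macaulay quotients of polynomial rings, Adv. Math. 21 (1976), 30--49.
\bibitem{s} P. Schenzel, Applications of dualizing complexes to Buchsbaum rings, Adv. Math. 44 (1982), 61--77.
\bibitem{sv} K. E. Smith and M. Van den Bergh, Simplicity of rings of differential operators in prime characteristic, Proc. London Math. Soc. 75 (1997), 32--62.
\bibitem{y1} K. Yanagawa, Alexander duality for Stanley-Reisner rings and squarefree $\N^n$-graded modules, J. Algebra 225 (2000), 630--645.
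\bibitem{y2} K. Yanagawa, Stanley-Reisner rings, sheaves, and Poincar\'e-Verdier duality, Math. Res. Lett. 10 (2003), 635--650.
\end{thebibliography}

\end{document}
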